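\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Vis}{\mathrm{Vis}}
\newcommand{\Tie}{\mathrm{Tie}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\title{The Sharp Transition to a Shock in TASEP with a Slow Bond}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\sloppy

\begin{abstract}
We lower the jump rate across one bond of the totally asymmetric simple exclusion process from $1$ to $1-\e$. We prove that the maximal current drops by $\exp(-(a+o(1))/\e)$ as $\e\to0$, which is the essential singularity predicted by Costin, Lebowitz, Speer and Troiani. We identify $a$ through a variational problem for the $\mathrm{Airy}_2$ process. If $T$ is the observation time, there is a sharp transition at $\e=3a/(2\log T)$: below it the Tracy-Widom fluctuations of the current are unchanged, and above it the loss of current is a power of $T$ larger than $T^{1/3}$. The proof derives a renormalization equation for last passage percolation with a defect line.
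\end{abstract}

\section{Introduction}
This paper is about the totally asymmetric simple exclusion process (TASEP) with a weak local obstacle. Each site of $\Z$ holds at most one particle, and a particle at $x$ moves to $x+1$, if that site is empty, at rate $1-\e v(x)$. Here $\e>0$ is small and $v\geq0$ is a fixed function with finite support and $\sum_x v(x)=1$. The choice $v=\one_{\{0\}}$ is the \emph{slow bond} of Janowsky and Lebowitz \cite{JL92}. We start with all sites $x\le 0$ occupied and all others empty, and let $N_T$ count the jumps from $0$ to $1$ up to time $T$. The current is
\[
j(\e)=\lim_{T\to\infty}N_T/T .
\]

Without the obstacle, $j(0)=1/4$, the density is continuous at the origin, and by \cite{Jo00}
\begin{equation}\label{gue}
\lim_{T\to\infty}\Pb\left(N_T\geq T/4-2^{-4/3}sT^{1/3}\right)=F_{\mathrm{GUE}}(s).
\end{equation}
A slow bond of any fixed strength gives $j(\e)<1/4$ \cite{BSS14}. A shock then stands at the origin, where the density jumps from $\frac12+\sqrt{1/4-j(\e)}$ to $\frac12-\sqrt{1/4-j(\e)}$ \cite{Se01}.

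How weak may the obstacle be and still produce a shock by time $T$? For a shock built into the initial data, the critical strength is of order $T^{-1/3}$, and Nejjar \cite{Ne18} described how the fluctuations change on that scale. For an obstacle we show that the critical strength is an exact multiple of $1/\log T$.

Let $B$ be a standard two-sided Brownian motion, $R$ a standard two-sided three-dimensional Bessel process with $R(0)=0$, and $\mathcal A_2$ the stationary $\mathrm{Airy}_2$ process, all independent. Set
\begin{equation}\label{Phi}
\Phi(x)=\E\sup_{y\in\R}\left\{B(y)+R(y)+\mathcal A_2(y)-(y-x)^2\right\},\qquad
a=\frac{8}{3\Phi''(0)},\qquad \alpha_c=\frac{3a}{2}.
\end{equation}
We will prove that $\Phi$ is analytic and $\Phi''(0)>0$. Our main result, Theorem \ref{main}, says that $1/4-j(\e)=e^{-(a+o(1))/\e}$. At finite times it takes the following form.

\begin{cor}\label{corintro}
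Let $T\to\infty$ and $\e\log T\to\alpha\in[0,\infty)$. If $\alpha<\alpha_c$, then \eqref{gue} holds. If $\alpha>\alpha_c$, then
\[
\frac{\log(T/4-N_T)}{\log T}\to1-\frac a\alpha>\frac13\qquad\text{in probability.}
\]
\end{cor}

\subsection{TASEP and Last Passage Percolation}
We use last passage percolation (LPP) in coordinates rotated by $45$ degrees. The vertices are the points $(x,t)\in\Z^2$ with $x+t$ even, and we call $t$ the time. A path $\pi$ steps from $(x,t)$ to $(x\pm1,t+1)$. We write $\pi_t$ both for its vertex and for its position at time $t$. The weights $\omega(z)$ are independent and exponential with mean $1$.

A \emph{potential} is a function $W$ from the vertices to $[0,1/2]$. Put $\omega^W=\omega/(1-W)$ and
\[
L^W(z,z')=\max_{\pi:z\to z'}\sum_{p\in\pi}\omega^W(p),\qquad L=L^0 .
\]
Maximizers for $L$ are called geodesics. A \emph{defect of width} $w\geq1$ is a potential $V$ that depends only on $x$ and vanishes outside the \emph{strip} $|x|\le w$. The vertices of column $x$ represent the successive jumps from $x$ to $x+1$. Thus for $V=\e v$ (see \cite{Se01}),
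\begin{equation}\label{link}
\Pb(N_T\geq N)=\Pb\big(L^V((0,0),(0,2N-2))\le T\big),\qquad
\frac1{j(\e)}=\lim_{N\to\infty}\frac{\E L^V((0,0),(0,2N))}{N}.
\end{equation}

\subsection{Related Works}
Fluctuations at shocks caused by deterministic initial data or by slow particles were found in \cite{FN15a}. The corresponding critical scalings are studied in \cite{FN15b,Ne18,QR20}. These works rest on exact solutions, and no exact solution is known for the slow bond. Its history is as follows.

\begin{itemize}
\item[i)] Janowsky and Lebowitz \cite{JL92,JL94} asked whether every $\e>0$ lowers the current. Simulations suggested a threshold near $\e=0.2$ \cite{HTN03}. Renormalization group arguments for directed polymers suggested that there is no threshold \cite{HN95}.
\item[ii)] From a series expansion, Costin, Lebowitz, Speer and Troiani \cite{CLST13} conjectured that $1/4-j(\e)\simeq\gamma e^{-a/\e}$, and estimated $a\approx2$.
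\item[iii)] Basu, Sidoravicius and Sly \cite{BSS14} proved $j(\e)<1/4$ for all $\e>0$, without a quantitative bound.
\item[iv)] Sarkar, Sly and Zhang \cite{SSZ24} proved $1/4-j(\e)=\mathcal O(\e^k)$ for every $k$. They left the order $e^{-c/\e}$ open, and noted that the method of \cite{BSS14} would at best give the lower bound $e^{-c/\e^2}$.
\end{itemize}

\subsection{Contributions of this paper}
We prove the conjecture in ii) on the logarithmic scale, including the existence of the constant $a$. The formula \eqref{Phi} expresses $a$ through universal objects, and the same $a$ governs every shape $v$ of the obstacle. We do not determine the prefactor of $e^{-a/\e}$. We also do not evaluate $a$ numerically, so we make no claim about the estimate $a\approx2$.

\subsubsection{Methods of proof}
A geodesic of length $n$ visits a given column about $n^{1/3}$ times, and its weight also fluctuates on the scale $n^{1/3}$. To first order, the defect therefore has the same relative strength on all scales. We define an effective strength $u(n)$ as the mean gain of an infinitely long geodesic from a defect of length $n$, summed over all positions of the geodesic and divided by $2n$. The first order is then conserved exactly, and we prove
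\[
u(2n)-u(n)\approx\tfrac14\Phi''(0)\log2\cdot u(n)^2 .
\]
The solution started from $\e$ blows up at $\log n=\alpha_c/\e$.

There are three steps. First, two pieces of the defect interact only if two disjoint paths are nearly tied, and we bound the probability of such ties without logarithmic loss. Second, a decoupling property of the geodesic allows us to replace the defect by a wide smooth one of total strength $u(n)$. Third, for a smooth defect the interaction can be computed by time reversal, and this produces $\Phi$.

Averaging over translates of the defect, and collecting gains from near ties on every scale, are ideas of \cite{BSS14}. Bounding the largest gain by induction over scales is the strategy of \cite{SSZ24}. The environment seen from a geodesic was constructed in \cite{MSZ21}, and its Brownian-Bessel scaling limit appears in \cite{DSV22}. We use a $\sigma$-finite version of it, in the spirit of \cite{NRY09}. The duality of geodesic trees comes from \cite{Pi16,Se20}. A precursor of our second step is the convergence of the local time of an unperturbed geodesic \cite{GZ22}.

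\textit{Outline.} Section \ref{results} states the results. Section \ref{deduce} derives them from the renormalization equation, Theorem \ref{flow}. Section \ref{secQ} sets up the model seen from a geodesic, and Sections \ref{secgain}--\ref{secpos} prove Theorem \ref{flow}.

\textbf{Notation} Positive constants $C,c$ may change from line to line. They may depend on $v$, but not on $\e$ or $n$. Integer parts are omitted where they play no role. For a measure $\Q$ we write $\Q[F;A]=\int_AF\,\mathrm d\Q$. Norms $\|\cdot\|_p$ are taken under $\Pb$. For a set $I$ of times, $W_I$ is the potential equal to $W$ at times in $I$ and to $0$ otherwise.

\section{Main Results}\label{results}

\subsection{The essential singularity of the current}
\begin{thm}\label{main}
The constant $a$ in \eqref{Phi} lies in $(0,\infty)$, and
\[
\lim_{\e\to0}\e\log\left(\tfrac14-j(\e)\right)=-a .
\]
\end{thm}
In particular, the density jump at a slow bond is $\exp(-(a+o(1))/(2\e))$.

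\subsection{The transition for Last Passage Times}
For finitely supported potentials put
\[
D(W,W')=\sup_{z,z'}\big(L^W(z,z')-L^{W'}(z,z')\big)\geq0 .
\]
Cutting a maximizer at a given time shows that $D(W_I,W'_I)$ is subadditive in the interval $I$. Cutting it at its first and last visit to a box containing both supports shows that, if $D>0$, the supremum is attained with $z,z'$ in that box. For a defect $V$ of width $w$ write $D_I=D(V_I,0)$ and
\[
d_V(n)=\max\Big\{w\sup V,\ \max_{|I|\le n}|I|^{-1/3}\,\E D_I\Big\},
\]
where $I$ runs over intervals. Subadditivity gives $d_V(kn)\le k\,d_V(n)$. We write $d(n)=d_{\e v}(n)$.

\begin{thm}\label{thmlpp}
Let $n\to\infty$ and $\e\log n\to\alpha\in[0,\infty)$. If $\alpha<\alpha_c$, then $d(n)=\mathcal O(\e)$. If $\alpha>\alpha_c$, then $d(n)\to\infty$.
\end{thm}
Thus below $\alpha_c$ all last passage times in a slab of duration $n$ change simultaneously by $o(n^{1/3})$. Every limit law on that scale is preserved, including the product laws of \cite{FN15a,Ne18} for point-to-point problems.

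\subsection{The renormalization equation}
Both theorems follow from the next one. The numbers $u(n)$ are defined in \eqref{defu}.

\begin{thm}\label{flow}
The function $\Phi$ is analytic. Put $\beta=\Phi''(0)/4$. For $n,k\in\{2,4,8,\dots\}$ the following holds.
\begin{itemize}
\item[i)] For fixed $n$, $u(n)=\e+\mathcal O(\e^2)$ as $\e\to0$.
\item[ii)] If $d(n)\le1/2$, then $c\,u(n)\le d(n)\le C(\e+\max_{k\le n}u(k))$.\item[iii)] For every $\eta>0$ there is $\delta(\eta)>0$ such that, if $n\geq1/\delta(\eta)$ and $d(n)\le\delta(\eta)$,
\[
|u(2n)-u(n)-\beta\log2\cdot u(n)^2|\le\eta\,d(n)^2 .
\]
\item[iv)] $\beta>0$.
\end{itemize}
\end{thm}

\section{Proof of Theorems \ref{main}, \ref{thmlpp} and Corollary \ref{corintro}}\label{deduce}
We need a standard estimate. Let $\mathsf B(\lambda)=[-\lambda n^{2/3},\lambda n^{2/3}]\times[-n,n]$.

\begin{prop}\label{F1}
For $n,\lambda\geq1$ the following holds with probability at least $1-Ce^{-c\lambda}$. Whenever $z'-z=(x,t)$ with $|x|\le t$, $0<t\le 2n$, and $z$ or $z'$ lies in $\mathsf B(1)$,
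\[
2t-\frac{2x^2}t-\lambda n^{1/3}\le L(z,z')\le2t-\frac{x^2}{4t}+\lambda n^{1/3}.
\]
\end{prop}
This is the parallelogram estimate of \cite{BSS14}, given for exponential weights in \cite[Theorem 4.2]{BGZ21}, summed over dyadic parallelograms. The true centering is $t+\sqrt{t^2-x^2}$. The slack in the coefficients of $x^2/t$ pays for the sum over directions, and for a union bound over steep pairs using the one-point estimates of \cite{LR10}.

\begin{lem}\label{moments}
For every defect $V$, interval $I$ and $p\geq1$, we have $\|D_I\|_p\le C_p\,d_V(|I|)\,|I|^{1/3}$.
\end{lem}
\begin{proof}
Take $p>3$ and let $f(n)=n^{-1/3}\max_{|I|=n}\|D_I\|_p$. Disjoint intervals give independent variables. Subadditivity and Rosenthal's inequality for nonnegative summands therefore give
\[
f(kn)\le C_pk^{2/3}d_V(n)+C_pk^{1/p-1/3}f(n).
\]
Fix $k$ so that the last coefficient is at most $1/2$, and iterate from $f(1)\le C_pw\sup V$. Lengths that are not powers of $k$ follow by subadditivity.
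\end{proof}

\begin{proof}[Proof of Theorem \ref{thmlpp}]
Note that $\alpha_c=1/\beta$. We may take $n$ dyadic and $\delta(\eta)\le\eta$. Fix a small $\eta$ and a dyadic $n_0\geq1/\delta(\eta)$. By Theorem \ref{flow} i), $u(k)\sim\e$ for $k\le n_0$.

Suppose $u$ increases from scale $n_0$ to scale $k$, and $d(k)\le\delta(\eta)$. Then $d(k)\asymp u(k)$ by ii). By iii) and iv) there is $\eta_0>0$ such that for $\eta\le\eta_0$
\[
\frac1{u(k)}-\frac1{u(2k)}=\beta\log2+\mathcal O(\eta)\geq c .
\]
By induction, up to the first scale at which $d$ exceeds $\delta(\eta)$, we have $d(k)\asymp u(k)$ and
\begin{equation}\label{solve}
\frac1{u(k)}=\frac{1+o(1)}\e-(\beta+\mathcal O(\eta))\log k .
\end{equation}
If $\alpha<\alpha_c$ and $\eta$ is small, this keeps $d(k)=\mathcal O(\e)$ for all $k\le n$.

Let $\alpha>\alpha_c$. Since $u>0$, \eqref{solve} forces $d$ to exceed $\delta(\eta)$ before $\e\log k=\alpha_c+\mathcal O(\eta)$. At that scale $u\geq c\,\delta(\eta)$. Continue the induction with $\eta_0$ in place of $\eta$. After a number of steps independent of $\e$, $d$ exceeds $\delta_0=\delta(\eta_0)$. Hence $\liminf d(n)\geq\delta_0$ for every $\alpha>\alpha_c$.

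Finally, $d(n)$ is convex in $\e$, since the weights $\omega/(1-\e v)$ are. Compare the three values $\e\log n=\alpha_c-\eta,\ \alpha_c+\eta,\ \alpha$. Convexity gives $\liminf d(n)\geq\delta_0(\alpha-\alpha_c)/(2\eta)$. Let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $n_\pm=e^{(\alpha_c\pm\eta)/\e}$. By Theorem \ref{thmlpp} and subadditivity, for small $\e$,
\begin{equation}\label{upper}
\E D_{[0,n]}\le Cn\,n_-^{-2/3}\qquad(n\geq n_-).
\end{equation}
With \eqref{link} this gives $1/j(\e)-4\le Cn_-^{-2/3}$.

For the lower bound fix a large $K$, and let $\ell$ be the first length with $d(\ell)\geq K$. For small $\e$, $\ell$ is large, $\ell\le n_+$ and $d(\ell)\le2K$. Some interval $I\subset(\ell,3\ell]$ has $\E D_I\geq K\ell^{1/3}$. Put
\[
X=L^{\e v}((0,0),(0,4\ell))-\omega^{\e v}(0,0)-8\ell .
\]
Route a path through the two vertices of the strip that realize $D_I$. Proposition \ref{F1} gives $\E X\geq(K-C)\ell^{1/3}\geq\ell^{1/3}$. Concatenating independent copies yields $1/j(\e)-4\geq c\,n_+^{-2/3}$. Let $\eta\to0$, and recall $a=2\alpha_c/3$.
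\end{proof}

\begin{proof}[Proof of Corollary \ref{corintro}]
For $\alpha<\alpha_c$ combine \eqref{gue}, \eqref{link} and Theorem \ref{thmlpp}. Let $\alpha>\alpha_c+\eta$, so that $T/n_+\to\infty$. Lemma \ref{moments} gives $\|X\|_2\le C\ell^{1/3}$. Apply Chebyshev's inequality to the sum of the copies of $X$, and Markov's inequality to \eqref{upper}. For $N\asymp T$, with probability tending to one,
\[
c\,Tn_+^{-2/3}\le L^{\e v}((0,0),(0,2N))-4N\le T^{1+\eta}n_-^{-2/3}.
\]
Use \eqref{link} and let $\eta\to0$.
\end{proof}

\section{The model seen from a geodesic}\label{secQ}

\subsection{Stationary profiles}
Let $h,g$ be the Busemann functions of the vertical direction. Their increments are the limits, as $k\to\infty$, of the increments of $L((0,-2k),\cdot)$ and $L(\cdot,(0,2k))$. They satisfy
\[
h(x,t)=\omega(x,t)+\max_\pm h(x\pm1,t-1),\qquad g(x,t)=\omega(x,t)+\max_\pm g(x\pm1,t+1).
\]
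The \emph{dual weights} are
\[
\omega^h(x,t)=\min_\pm h(x\pm1,t+1)-h(x,t),\qquad\omega^g(x,t)=\min_\pm g(x\pm1,t-1)-g(x,t).
\]
So $-h$ evolves backwards, and $-g$ forwards, by LPP in the dual weights.

For a path $\pi$ from $z$ to $z'$, define its \emph{regret} and its \emph{dual regret} as
\[
h(z')-h(z)-\sum_{\pi\setminus z}\omega,\qquad h(z')-h(z)-\sum_{\pi\setminus z'}\omega^h .
\]
Both are nonnegative and additive along the path. The \emph{$h$-geodesic} of a vertex runs backwards from it with zero regret. Its \emph{dual geodesic} runs forwards with zero dual regret. All notions and statements for $h$ have time reversed versions for $g$, which we use freely.

We rely on three known facts.
\begin{itemize}
\item[(B)] The increments of $h(\cdot,t)$ are i.i.d.\ with density $e^{-|y|/2}/4$. The $\omega^h$ at times before $t$ are i.i.d.\ exponential with mean $1$. These two families and the weights after time $t$ are independent \cite{BCS06,Se20}.
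\item[(C)] The $h$-geodesics of two vertices at the same time and at distance $r$ are disjoint for $\sigma$ steps with probability at most $C(r/\sigma^{2/3})^{0.99}$ \cite{SS20,Zh20}.
\item[(A)] The process $y\mapsto(L((2yn^{2/3},0),(0,n))-2n)/(2n^{1/3})$ converges in law, locally uniformly, to $\mathcal A_2(y)-y^2$ \cite{BP08,FO18}.
\end{itemize}

\begin{lem}\label{F2}
With probability at least $1-Ce^{-c\lambda}$:
\begin{itemize}
\item[a)] $|h(x,t)-h(0,0)-2t|\le\lambda n^{1/3}$ on $\mathsf B(1)$.
\item[b)] During $[-n,n]$, every path that meets $\mathsf B(\lambda)$ and has regret or dual regret at most $\lambda n^{1/3}$ stays in $\mathsf B(6\lambda)$. So does every geodesic with both ends in $\mathsf B(\lambda)$.
\end{itemize}
\end{lem}
\begin{proof}
For a), write $h$ as a last passage time from its random walk profile at time $-n-1$, and use Proposition \ref{F1}. For b), a path that travels a distance $\lambda n^{2/3}$ falls short of twice its duration by $c\lambda^2n^{1/3}$. This follows from Proposition \ref{F1} for $\omega$ or $\omega^h$ on $\mathcal O(\lambda)$ translates of $\mathsf B(1)$. On the same translates apply a) with a small multiple of $\lambda$. The regret then exceeds $\lambda n^{1/3}$ once $\lambda$ is large. A geodesic with ends in $\mathsf B(\lambda)$ is trapped between the $h$-geodesics of $(\pm3\lambda n^{2/3},n)$.
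\end{proof}

\begin{lem}\label{planar}
\begin{itemize}
\item[a)] A dual geodesic, shifted by $(0,1)$, crosses no $h$-geodesic.
\item[b)] Let $\pi<\pi'$ be disjoint paths on $[s,t]$. There is a path on $[s-1,t]$ ending in $[\pi_t,\pi'_t]$ whose dual regret is at most the sum of the regrets of $\pi$ and $\pi'$.
\end{itemize}
\end{lem}
\begin{proof}
Let $p,p'$ be the two predecessors of a vertex $z$. They are also the two successors of $z^-=z-(0,2)$. After the shift, the edge $(z^-,p)$ crosses the edge $(p,z)$ and no other. The dual regret of $(z^-,p')$ and the regret of $(p,z)$ both equal $(h(p')-h(p))_+$. This gives a).

For b), start a shifted path between $\pi$ and $\pi'$. Take the step of zero dual regret unless it crosses $\pi$ or $\pi'$. In that case the other step is free, because the paths cannot both visit $z$. Its cost is the regret of the edge that was avoided. On reaching time $t$ in the shifted picture, add one step of zero dual regret.
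\end{proof}

\subsection{The measure $\Q$}
Order the edges $(z,z')$ between times $t$ and $t+1$ from left to right, and put $S_t(z,z')=h(z)+g(z')$. The steps of $S_t$ are alternately increments of $h(\cdot,t)$ and of $g(\cdot,t+1)$, so $S_t$ is a random walk. We call these steps, the $\omega^h$ before time $t$ and the $\omega^g$ after time $t+1$ the \emph{coordinates at time $t$}. They are independent under $\Pb$. Each weight, and each increment of $h$ or $g$, is a function of finitely many of them.

Let $X$ be a one-sided walk with these steps, $X_0=0$, and $p_N=\Pb(\max_{i\le N}X_i\le0)\asymp N^{-1/2}$. Overshoots are exponential with mean $2$, so $H(y)=1+y/2$ is harmonic for the walk killed below $0$. Moreover (see \cite{Ko76,BD94}),
\begin{equation}\label{ratio}
\Pb(\max_{i\le N}X_i\le y)/p_N\to H(y),\quad\text{and the left side is at most }CH(y).
\end{equation}
Define a $\sigma$-finite measure $\Pi$ on paths tending to $-\infty$ by
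\[
\Pi[F;\sup X\le y]=\E[F\,H(y-X_k);\max_{i\le k}X_i\le y],\qquad F=F(X_1,\dots,X_k),\quad y\geq0 .
\]
These Doob transforms are consistent in $k$ and $y$. The formula shows that $\Pi$ is the product of the original law of the first $k$ steps and a copy of $\Pi$ for the remaining steps.

Let $\Q$ be the measure under which the two halves of $S_t$ have distribution $\Pi\otimes\Pi$, while the dual weights among the coordinates keep their independent laws. Then $S_t$ has a unique maximal edge. Extend this edge by the $h$-geodesic and the $g$-geodesic to a bi-infinite path $\gamma$.

Let $\mathcal F_\rho$ be generated by the coordinates in $|x|\le\rho$. For a set $J$ of edges in this range and $\mathcal F_\rho$-measurable $F\geq0$,
\begin{equation}\label{dens}
\Q[F;\gamma\text{ uses }J]=\E[FZ^J_\rho],\qquad
Z_\rho^J=\one_{\{e\in J\}}H\big(S_t(e)-S_t(-\rho)\big)H\big(S_t(e)-S_t(\rho)\big).
\end{equation}
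Here $e$ maximizes $S_t$ in the range and $\pm\rho$ denote its extreme edges. The $Z^J_\rho$ form a martingale in $\rho$, and $\|Z^J_\rho\|_2\le C\rho$. Each edge lies on $\gamma$ with mass $1$, and so each vertex does with mass $2$.

The measure $\Q$ does not depend on $t$. Indeed, let $z$ be a vertex at time $t+1$, and let $F$ be a bounded function of finitely many coordinates. By \eqref{ratio} and \eqref{dens}, the constructions at times $t$ and $t+1$ both give
\[
\Q[F;z\in\gamma]=\lim_{N\to\infty}p_N^{-2}\,\E\big[F;\ z\text{ maximizes }h+g-\omega\text{ on }[-N,N]\times\{t+1\}\big].
\]
Hence $\Q$ is invariant under lattice translations and time reversal. We write $\Q^\circ=\Q(\cdot\mid\gamma_0=0)$. On translation invariant events, $\Q^\circ$ agrees with $\Q(\cdot\mid\gamma_t\in J)$ for every $t$ and finite $J$.

By the product structure of $\Pi$, any finite set of coordinates splits off from $\Q$ as an independent factor with its $\Pb$-law. Consequently:
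\begin{itemize}
\item[(G)] A transformation involving finitely many coordinates has the same likelihood ratio under $\Q$ as under $\Pb$.
\end{itemize}
This applies to rescaling finitely many weights in a time slab, with $h$ below the slab and $g$ above it held fixed. It also applies to the following \emph{bumps}.

Let $J$ consist of $r$ consecutive vertices at one time. Let $\psi_J$ equal $1$ on $J$ and decrease by $1/r$ per vertex outside $J$, down to $0$. Call its support $J^+$. Add $\theta\psi_J$ to the profile of $h$ or $g$ at that time, with $|\theta|\le\Lambda r^{1/2}$. Let $X_i$ and $a_i$ be the increments of the profile and of $\psi_J$. By convexity of $|\cdot|$, the likelihood ratio is at most
\begin{equation}\label{bump}
\Lambda_J=\exp\Big(\Lambda r^{1/2}\Big|\sum_i a_i\,\mathrm{sgn}X_i\Big|\Big).
\end{equation}
Since $\sum a_i^2=2/r$, each moment of $\Lambda_J$ is bounded in terms of $\Lambda$. By \eqref{dens}, $\Q[\Lambda_J^p;\gamma\text{ visits }J^+]\le C_{p,\Lambda}r$.

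\subsection{Estimates under $\Q$}
Consider the box $[-\rho,\rho]\times[t-\rho^{3/2},t+\rho^{3/2}]$. Call an event or variable \emph{$\rho$-local} if it is determined by the increments of $h,g$ in the box and by passage times $L^W$ between its vertices, with $W$ supported in the box.

\begin{lem}\label{transfer}
Let $A$ be $\rho$-local.
\begin{itemize}
\item[a)] $\Q(A,|\gamma_t|\le\rho)\le C\rho\,\Pb(A)^{1/3}$.
\item[b)] For each $\theta>0$ there are $\lambda,c'>0$ such that $\Pb(A)\geq\theta$ implies $\Q(A,|\gamma_t|\le\lambda\rho)\geq c'\rho$.
\end{itemize}
\end{lem}
\begin{proof}
Resample the coordinates outside $|x|\le\mu\rho$, and apply Lemma \ref{F2} b) to both configurations. With probability $1-Ce^{-c\mu}$ the following happens. Dual geodesics from $|x|\le\mu\rho/6$ stay in the unchanged region, so $h$ up to time $t$, $g$ after time $t$, and the weights agree there. Geodesics, $h$-geodesics and $g$-geodesics from the box stay in this smaller region. So do maximizers for $L^W$, whose excursions from the box are geodesics. Hence $\one_A$ is unchanged.

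Thus $F_\mu=\Pb(A\mid\mathcal F_{\mu\rho})$ satisfies $\|\one_A-F_\mu\|_2\le Ce^{-c\mu}$. Also $F_\mu=\one_A$ for large $\mu$. Summing $\E[(F_{2\mu}-F_\mu)Z^J_{2\mu\rho}]$ over $\mu=\lambda,2\lambda,\dots$ gives, for $J\subset[-\lambda\rho,\lambda\rho]$,
\[
\big|\Q(A,\gamma\text{ uses }J)-\E[Z^J_{\lambda\rho};A]\big|\le C\rho e^{-c\lambda}.
\]
For a), use Cauchy-Schwarz and take $\lambda=C(1+|\log\Pb(A)|)$. For b), take $J=[-\lambda\rho,\lambda\rho]$ with $\lambda$ large. By Donsker's theorem, $Z^J_{\lambda\rho}\geq c_\theta\lambda\rho$ with probability at least $1-\theta/2$.
\end{proof}

The next lemma says that good paths and good dual paths avoid each other. Let $J$ consist of $r$ consecutive vertices at time $t$. Let $\mathcal P(J,\sigma)$ be the event that some path of $\sigma$ steps starts in $J$ and has regret at most $r^{1/2}$. Let $\mathcal D(J,\sigma)$ be the event that some path of $\sigma$ steps ends in $J$ and has dual regret at most $r^{1/2}$.

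\begin{lem}\label{land}
With $\eta=r/\sigma^{2/3}$,
\[
\Pb(\mathcal P(J,\sigma)\cap\mathcal D(J,\sigma))\le C\eta^{1.8},\qquad
\Q(\mathcal D(J,\sigma),\gamma_t\in J)\le Cr\eta^{0.9}.
\]
\end{lem}
\begin{proof}
On $\mathcal D$, subtract $2r^{1/2}\psi_J$ from $h(\cdot,t)$ and keep the dual weights. Then some dual geodesic of $\sigma$ steps ends in $J^+$. By Lemma \ref{planar} a) and (C), the latter event has probability at most $C\eta^{0.99}$. H\"older's inequality and \eqref{bump} give $\Pb(\mathcal D)\le C\eta^{0.9}$. By enlarging $J$, the same event with tolerance $\lambda r^{1/2}$, $\lambda\ge1$, has probability at most $C\lambda^2\eta^{0.9}$.

Let $\mathcal G$ be generated by the increments of $h$ inside $J$, and let $O$ be the oscillation of $h$ on $J$. Resampling these increments moves the profile by at most the sum of the old and new oscillations. Hence
\[
\Pb(\mathcal D\mid\mathcal G)\le C(1+O^2/r)\eta^{0.9}.
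\]
By (B), $\mathcal P$ is the image of $\mathcal D$ under $h\to-h$ and time reversal, so it obeys the same bound. Given $h(\cdot,t)$, the two events are independent.

Orient the increments outside $J$ away from $J$. Then $\mathcal D$ is increasing in them, while $\mathcal P$ is decreasing. Harris' inequality conditionally on $\mathcal G$ gives the first claim. The variable $Z_\rho$ for the edges leaving $J$ is also decreasing, and its conditional mean given $\mathcal G$ is at most $C(r+O^2)$ by the martingale property. The second claim follows in the same way from \eqref{dens} with $\rho$ large.
\end{proof}

\section{Gains and near ties: proof of Theorem \ref{flow} i), ii)}\label{secgain}
For finitely supported $W$, the \emph{$W$-value} of a bi-infinite path $\pi$ is the limit of
\[
h(\pi_s)+\sum_{s<t<s'}\omega^W(\pi_t)+g(\pi_{s'})
\]
as $(s,s')$ grows to $\Z$. Once $(s,s')$ covers the support of $W$, this expression is nonincreasing. Under $\Q$ the maximal value $M(W)$ is finite, and $M=M(0)$ is attained by $\gamma$. Define the \emph{gain} and the \emph{effective strength} by
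\begin{equation}\label{defu}
G(W)=M(W)-M,\qquad u_V(n)=\frac{\Q[G(V_{(0,n]})]}{2n},\qquad u(n)=u_{\e v}(n).
\end{equation}
Clearly $G(W)-G(W')\le D(W,W')$.

\subsection{Near ties}
Let $V$ be a defect of width $w\le n^{2/3}$, and let $d>0$ satisfy $d_V(n)\le d\le1/2$. Fix a time $t$, put $I=(t-4n,t+4n]$, and let $\tau\in[n/K,n]$ be an integer. A path is a \emph{candidate} if its $W$-value is at least $M(W)-dn^{1/3}$ for some potential $W\le V_I$. We define two events.
\begin{itemize}
\item[] $\Vis$: some candidate $\pi$ visits the strip during $I$.
\item[] $\Tie$: some such $\pi$ is disjoint from another candidate $\pi'$ during $(t-\tau,t+\tau]$.
\end{itemize}
An event or variable belongs to the \emph{past} if it is determined by $h$ up to time $t$, and to the \emph{future} if it is determined by $g$ after time $t$.

\begin{lem}\label{tie}
Let $\Delta^-,\Delta^+\geq0$ be $(5n)^{2/3}$-local and belong to the past and the future, respectively. Put $\Delta=\Delta^-+\Delta^+$ and $\|\Delta\|=\|\Delta^-\|_{200}+\|\Delta^+\|_{200}$. Then
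\[
\Q[\Delta;\Vis]\le Cn^{2/3}\|\Delta\|,\qquad\Q[\Delta;\Tie]\le C_K\,d\,n^{2/3}\|\Delta\| .
\]
\end{lem}
\begin{proof}
\emph{Step 1: a regular environment.} Assume $\|\Delta\|=1$. Call the past $\lambda$-regular if
\begin{itemize}
\item $\Delta^-\le\lambda$ and $D_{(t-4n,t]}\le\lambda dn^{1/3}$;
\item during $(t-4n,t]$, paths that meet the strip and have regret at most $10\lambda n^{1/3}$ stay in $|x|\le C\lambda n^{2/3}$;
\item during $(t-w^{3/2},t]$, paths with both ends in the strip have weight at most $\lambda w^{3/2}$.
\end{itemize}
Define this for the future symmetrically. Let $\lambda\in\{1,2,4,\dots\}$ be minimal such that both are $\lambda$-regular. Let $A$ be the event that the past is not $\lambda/2$-regular, or the whole space if $\lambda=1$. By time reversal it suffices to bound, for each $\lambda$, the contribution of $A$. By Proposition \ref{F1} and Lemmas \ref{moments}, \ref{F2}, \ref{transfer},
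\begin{equation}\label{Abound}
\Q(A,|\gamma_t|\le C\lambda^2n^{2/3})\le C\lambda^2n^{2/3}\lambda^{-200/3}.
\end{equation}

Put $\delta=10\lambda dn^{1/3}$. Cut a candidate at an earlier vertex $z$ and at time $t$. Replace the three pieces by geodesics and drop the potential. This lowers the value by at most $3\lambda dn^{1/3}$. Hence:
\begin{itemize}
\item[(1)] The edge of the candidate at time $t$ has $S_t\geq M-\delta$, and the geodesic from $z$ to its vertex at time $t$ has regret at most $\delta$.
\item[(2)] The candidate itself has regret at most $\delta/2$ on $(t-\sigma,t]$, provided that it avoids the strip there or that $\sigma\le w^{3/2}$.
\end{itemize}
For (2) we keep the middle piece, on which the potential contributes at most $2\lambda w^{3/2}\sup V\le2\lambda dn^{1/3}$. By (1) and its time reversal, $|\pi_t|\le C\lambda n^{2/3}$.

\emph{Step 2: two near maxima.} Let $r\geq\max(1,\delta^2)$, let $J$ consist of $r$ consecutive vertices at time $t+1$, and let $A'$ belong to the past. Let $E_J$ be the event that an edge into $J$ has $S_t\geq M-\delta$. Let $E_J'$ be the event that, in addition, so does an edge that does not end in $J^+$.

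Add $\theta\psi_J$ to $g(\cdot,t+1)$, with $\theta\in[2r^{1/2},3r^{1/2}]$. This preserves $A'$. On $E_J$ the new $\gamma$ visits $J^+$. On $E_J'$, the new maximum over edges into $J^+$ exceeds the maximum over the other edges by an amount within $\delta$ of $\theta$. Using (G), and averaging over $\theta$ for the second bound,
\begin{align}
\Q(E_J\cap A')&\le\Q[\Lambda_J;\gamma_{t+1}\in J^+,A'],\label{one}\\
\Q(E'_J\cap A')&\le2\delta r^{-1/2}\,\Q[\Lambda_J;\gamma_{t+1}\in J^+,A'].\label{two}
\end{align}
For $\Vis$, take $r=\max(\delta^2,n^{2/3})$ and sum \eqref{one} over blocks $J$ covering the possible $\pi_{t+1}$. Cauchy-Schwarz and \eqref{Abound} give a bound which, multiplied by $\Delta\le2\lambda$, is summable over $\lambda$.

\emph{Step 3: the distance between the candidates.} Let $r_0$ and $r_1$ be the least powers of two with $r_0\geq\max(1,\delta^2)$ and $r_1\geq\max(r_0,n^{2/3})$. On $\Tie$ put $k=|\pi_{t+1}-\pi'_{t+1}|/2\geq1$. Let $r\in[r_0,r_1]$ be the largest power of two with $2r-1\le k$. If there is none, put $r=r_0$; then $r_0>1$, and so $\delta r^{-1/2}\geq1/2$.

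Partition the vertices at time $t+1$ into blocks of size $r$, and let $J$ contain $\pi_{t+1}$. In the first case $E_J'$ occurs, and in the second $E_J$ does. In both cases we may use the right side of \eqref{two} as a bound.

If $r<r_1$, then $k<4r$, and we obtain a further event $A_J$ of the past. Let $x_J$ be the centre of $J$, and let $\hat J$ consist of the $20r$ vertices at time $t$ nearest to it. Put
\[
\rho=\min\{\tau^{2/3},\max(w,|x_J|/3)\},\qquad\eta=r/\rho,\qquad\sigma^{2/3}=r\eta^{-0.99}=\rho\,\eta^{0.01}.
\]
Suppose $\eta$ is below a small constant. If (2) applies to both candidates, Lemma \ref{planar} b) gives $\mathcal D(\hat J,\sigma)$. Otherwise $|x_J|>3w$, and one candidate visits the strip during $(t-\sigma,t]$. By (1), some path of at most $\sigma$ steps with regret at most $\sigma^{1/3}$ then travels a distance $\rho$ and ends in $\hat J$.

Let $A_J$ be the union of these two events. Apply Lemma \ref{land} to the first, and Lemmas \ref{F2} b) and \ref{transfer} a) to the second:
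\[
\Q(A_J,\gamma_{t+1}\in J^+)\le Cr\eta^{0.89}+C\rho\exp(-c\eta^{-0.01})\le Cr\eta^{0.8}.
\]
If $\eta$ is not small, or if $r=r_1$, let $A_J$ be the whole space, for which the left side is at most $Cr$. Since $|x|^{-0.8}$ is integrable at $0$, the sum over the possible $J$ satisfies
\begin{equation}\label{AJ}
\sum_J\Q(A_J,\gamma_{t+1}\in J^+)\le C_K\lambda^2n^{2/3}(r/n^{2/3})^{0.8}.
\end{equation}

\emph{Step 4: summation.} Use \eqref{two} with $A'=A\cap A_J$ and sum over $J$. Apply H\"older's inequality to the factors $\Lambda_J,\one_A,\one_{A_J}$ with exponents $10,10,5/4$. By \eqref{bump}, \eqref{Abound} and \eqref{AJ}, the mass for given $\lambda,r$ is at most
\[
C_K\,\delta r^{-1/2}\lambda^2n^{2/3}\lambda^{-20/3}(r/n^{2/3})^{0.64}
\le C_K\,d\,n^{2/3}\lambda^{3-20/3}(r/n^{2/3})^{0.14}.
\]
Multiply by $2\lambda$, sum over dyadic $r\le C\lambda^2n^{2/3}$, and then sum over $\lambda$.
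\end{proof}

We draw three consequences, for $V,n,d$ as above. First, $G(V_{(0,n]})>0$ implies $\Vis$, so
\begin{equation}\label{Gmom}
\Q[G(V_{(0,n]})^p]\le C_p(dn^{1/3})^pn^{2/3}\qquad(p\geq1).
\end{equation}

Second, gains are almost additive along $\gamma$. For an interval $I=(s,s']$ define the \emph{block gain}
\[
b_I(W)=L^W(\gamma_{s+1},\gamma_{s'})-L(\gamma_{s+1},\gamma_{s'}).
\]
\begin{lem}\label{linear}
Fix $k$ and split $(0,n]$ into $k$ equal blocks $I_i$. For $W\le V_{(0,n]}$ we have $\sum_ib_{I_i}(W)\le G(W)$. Moreover $\Q[G(W)-\sum_ib_{I_i}(W)]=o(dn)$ as $n\to\infty$ and $d\to0$.
\end{lem}
\begin{proof}
The inequality follows by improving $\gamma$ in each block. Put a window of length $\ell=n/K$ on both sides of each endpoint of a block. Suppose the maximizer for $W$ meets $\gamma$ in every window. Cutting both paths at the meeting points shows that $G(W)-\sum_ib_{I_i}(W)$ is at most the sum of $D$ over the windows. If instead they fail to meet in some window, and $G(W)>0$, then $\Tie$ occurs for that window. By Lemmas \ref{moments} and \ref{tie}, the integral is at most $CkK^{-1/3}dn+kC_Kd^2n$. Take $K$ large.
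\end{proof}

Third, we control the \emph{interaction}
\[
T_\ell(W)=G(W_{(-\ell,\ell]})-G(W_{(-\ell,0]})-G(W_{(0,\ell]}).
\]
It determines the change of $u_V$, since by translation invariance
\begin{equation}\label{uT}
u_V(2n)-u_V(n)=\Q[T_n(V)]/(4n).
\end{equation}

\begin{lem}\label{inter}
Let $W\le V$ and $W'\le V'$, where $V,V'$ are defects of width at most $\ell^{2/3}$ with $d_V(\ell),d_{V'}(\ell)\le d\le1/2$. Put $U=T_{2\ell}-T_\ell$. Then $\Q[|U(W)|]\le Cd^2\ell$ and
\[
\Q[|U(W)-U(W')|]\le Cd\ell^{2/3}\sum_I\|D(W_I,W'_I)+D(W'_I,W_I)\|_{200},
\]
where $I$ runs over the eight blocks of length $\ell/2$ in $(-2\ell,2\ell]$.
\end{lem}
\begin{proof}
Number the four blocks of length $\ell$ in $(-2\ell,2\ell]$ from $1$ to $4$, and let subscripts list the blocks on which $W$ is switched on. Then
\[
U(W)=(G_{1234}+G_2-G_{12}-G_{234})+(G_{234}+G_3-G_{23}-G_{34}).
\]
If the maximizers for $1234$ and $2$ meet in block $2$, exchanging their tails shows that the first bracket is at most $0$. If those for $12$ and $234$ meet there, it is at least $0$. Moreover, a positive bracket forces the maximizer for $1234$ to visit the strip in block $1$, and a negative bracket forces the one for $12$ to do so. So the first bracket vanishes outside $\Tie$ with $t=-\ell/2$, $\tau=\ell/2$. Likewise the second vanishes outside $\Tie$ with $t=\ell/2$.

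Apply Lemma \ref{tie} for $V$ and for $V'$, bounding differences of gains by subadditivity of $D$. This proves the second claim. The first is the case $W'=0$.
\end{proof}

\subsection{From $\gamma$ to all endpoints}
The following proposition turns an estimate under $\Q$ into one that is uniform over all passage times.

\begin{prop}\label{uniform}
For each $\theta>0$ there are $c_\theta>0$, $n_\theta$ and a power of two $k$ with the following property. Let $n\geq n_\theta$, and let $V,V'$ be defects of width at most $n^{2/3}$ with $d_V(n),d_{V'}(n)\le d\le1/2$. If $\E D(V_{(0,n]},V'_{(0,n]})\geq\theta dn^{1/3}$, then for some interval $I\subset(0,n]$ with endpoints in $(n/k)\Z$,
\[
\Q\big(G(V_I)-G(V'_I)\geq\theta dn^{1/3}/4\big)\geq c_\theta n^{2/3}.
\]
\end{prop}
\begin{proof}
\emph{Step 1: removing the ends.} Split $(0,n]$ into $k$ equal windows. By Lemma \ref{moments} with $p=6$, the largest $D$ over a window has mean at most $Ck^{-1/6}dn^{1/3}$.

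Let $z,z'\in\mathsf B(1)$ realize $D(V_{(0,n]},V'_{(0,n]})$. From the windows that meet the time span of $z,z'$, discard the first two and the last two. Let $I$ be the union of the others. For $k$ large, the second moment bound of Lemma \ref{moments} shows that, with probability at least $c_1=c_1(\theta)>0$,
\begin{equation}\label{core}
L^{V_I}(z,z')-L^{V'_I}(z,z')\geq\theta dn^{1/3}/4 .
\end{equation}

Let $\Gamma$ be the maximizer for $L^{V_I}(z,z')$. It is a geodesic in the two windows adjacent to $I$, and also on its excursions from the strip. By Proposition \ref{F1} and Lemma \ref{F2} there is $\lambda=\lambda(\theta)$ such that the following holds outside probability $c_1/4$. The path $\Gamma$ stays in $\mathsf B(\lambda)$. Its regret in the window before $I$, and its regret with respect to $g$ in the window after $I$, are at most $\lambda n^{1/3}$.

\emph{Step 2: joining $\Gamma$ to the stationary trees.} Split each window into $N$ slabs of length $2\sigma$. At the middle time of each slab, split $|x|\le\lambda n^{2/3}$ into blocks $J$ of $r=\sigma^{2/3}/N$ vertices. There are $\mathcal O(N^{5/3})$ blocks. Call the slab bad if $\mathcal P(J^+,\sigma)\cap\mathcal D(J^+,\sigma)$ occurs for one of them. By Lemma \ref{land} this has probability $\mathcal O(N^{5/3-1.8})$. For large $N$, outside probability $c_1/4$, fewer than half of the slabs in each window are bad.

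In the window before $I$, the regret of $\Gamma$ exceeds $r^{1/2}$ in only $\mathcal O(N^{5/6})$ slabs. So some slab has neither flaw. Let $s$ be its middle time and $J\ni\Gamma_s$. Then $\mathcal P(J^+,\sigma)$ occurs, and so $\mathcal D(J^+,\sigma)$ does not. By Lemma \ref{planar} b), every $h$-geodesic from $J^+$ meets $\Gamma$. In the same way we find a time $s'$ after $I$ and a block $J'\ni\Gamma_{s'}$ such that every $g$-geodesic from $J'^+$ meets $\Gamma$.

Let $m(W;J,J')$ be the maximum of $h(\pi_s)+\sum_{s<t<s'}\omega^W(\pi_t)+g(\pi_{s'})$ over paths from $J$ to $J'$. Take the maximizer for $m(V'_I;J^+,J'^+)$. Extend it along the $h$- and $g$-geodesics until it meets $\Gamma$, and splice it into $\Gamma$. Regrets are nonnegative, so the left side of \eqref{core} is at most
\[
Y=m(V_I;J,J')-m(V'_I;J^+,J'^+).
\]
The number of choices of $(I,s,s',J,J')$ is bounded in terms of $\theta$. For one deterministic choice, $\Pb(Y\geq\theta dn^{1/3}/4)\geq c_2(\theta)>0$.

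\emph{Step 3: attracting $\gamma$.} By Lemma \ref{transfer} b), the event $\{Y\geq\theta dn^{1/3}/4,\ |\gamma_s|\le\lambda'n^{2/3}\}$ has $\Q$-mass at least $2c_3n^{2/3}$, for suitable $\lambda',c_3$. For $\Lambda$ large, Lemma \ref{transfer} a) shows that on a subset $E$ of mass at least $c_3n^{2/3}$ we also have
\[
M(V'_I)<m(0;J,J')+\Lambda n^{1/3}.
\]
Add $\Lambda n^{1/3}\psi_J$ to $h(\cdot,s)$ and $\Lambda n^{1/3}\psi_{J'}$ to $g(\cdot,s')$, keeping the weights in between. On $E$, the new maximizers for $0$ and for $V'_I$ pass through $J^+$ and $J'^+$. So the new value of $G(V_I)-G(V'_I)$ is at least $Y$. Let $E'$ be the image of $E$. By (G), \eqref{bump} and Cauchy-Schwarz, $\Q(E)\le C_\theta n^{1/3}\Q(E')^{1/2}$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flow} ii)]
The lower bound on $d(n)$ is \eqref{Gmom}, with monotonicity for the finitely many $n<w^{3/2}$. We prove the upper bound for every defect with $d=d_V(n)\le1/2$, in the form
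\begin{equation}\label{harnack}
d_V(n)\le C\Big(w\sup V+\max_{w^{3/2}\le k\le n}u_V(k)\Big),\qquad k\text{ dyadic},
\end{equation}
with an absolute constant $C$. We may assume $d=|I|^{-1/3}\E D_I$ for some interval $I$. If $|I|\le Cw^{3/2}$, bound $D_I$ by $2\sup V$ times the largest passage time between vertices of the strip during $I$. This gives $d\le Cw\sup V$. Otherwise subadditivity gives a dyadic $k\in(|I|/2,|I|]$ with $\E D_{(0,k]}\geq dk^{1/3}/3$. Proposition \ref{uniform} with $V'=0$, and the monotonicity of $G$, give $u_V(k)\geq cd$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flow} i)]
Under $\Q^\circ$ the sequence $\omega(\gamma_t)$ is stationary. Its sum over $(0,n]$ equals $h(\gamma_n)-h(\gamma_0)$, whose mean is $2n+\mathcal O(n^{1/3})$ by Lemmas \ref{F2} and \ref{transfer}. Hence $\Q[\omega(z);z\in\gamma]=4$.

Fix a bounded interval $I$, and let $\ell_\e$ be the likelihood ratio of the weights $\omega^{\e v_I}$. Differentiating the maximum and using (G),
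\[
\frac{\mathrm d}{\mathrm d\e}\Q[G(\e v_I)]=\sum_z\frac{v_I(z)}{1-\e v_I(z)}\,\Q[\omega(z)\ell_\e;z\in\gamma]=4\sum_zv_I(z)+\mathcal O(\e).
\]
The error bound holds because the density in \eqref{dens} has all moments. A column has a vertex at every second time, so $u(n)=\e+\mathcal O(\e^2)$.
\end{proof}

The linear term $\e\sum_{z\in\gamma}v_I(z)\omega(z)$ is at most $G(\e v_I)$, has the same integral up to $\mathcal O(\e^2)$, and cancels in $T_\ell$. So $\Q[|T_\ell(\e v)|]=\mathcal O(\e^2)$ for fixed $\ell$. Summing Lemma \ref{inter} over dyadic scales gives
\begin{equation}\label{crude}
\Q[|T_\ell(\e v)|]\le Cd(\ell)^2\ell\qquad\text{for dyadic $\ell$ with }d(\ell)\le1/2 .
\end{equation}

\section{The second order term: proof of Theorem \ref{flow} iii)}\label{secsharp}
We first check that $\Phi$ is analytic. Let $Y_k$ be the maximum of $B(y)+R(y)+\mathcal A_2(y)-y^2$ over $|y|\le k$. Adding the drift $2x$ to $B$ by the Cameron-Martin formula gives
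\[
\Phi(x)+x^2=\E Y_0+\sum_{k\geq1}\E\big[(Y_k-Y_{k-1})e^{2x(B(k)-B(-k))-4x^2k}\big].
\]
Because of the parabola, $\|Y_k-Y_{k-1}\|_2\le Ce^{-ck^2}$. So the series converges locally uniformly for complex $x$.

For the rest of this section let $V=\e v$, and take any sequence of pairs $(n,\e)$ with $n\to\infty$ dyadic and $d=d(n)\to0$. Put $s=u(n)\le Cd$. By \eqref{uT} we must show
\begin{equation}\label{goal}
\Q[T_n(V)]=\Phi''(0)\log2\cdot s^2n+o(d^2n).
\end{equation}

Let $K$ be a large power of $4$, $m=n/K$ and $w=m^{2/3}$. Fix a smooth probability density $f$ supported in $[-1,1]$, and define the smooth defect
\[
V'(x)=\frac sw\,f\Big(\frac xw\Big).
\]
For small $\theta>0$ let $\chi:\R\to[0,1]$ be smooth, supported in $\theta/2<|t|<1$, and equal to $1$ for $\theta\le|t|\le1-\theta$. Put $W(x,t)=V'(x)\chi(t/n)$.

\subsection{The smooth defect}
\begin{prop}\label{smooth}
Fix $K$ and $\chi$.
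\begin{itemize}
\item[a)] We have $u_{V'}(k)=s(1+o(1))$ for dyadic $k\in[m,n]$. For large $n$, $d_{V'}(n)\le Cs$ with $C$ independent of $K$.
\item[b)] With $\xi,\xi'$ independent of density $f$,
\[
\frac{\Q[T_n(W)]}{s^2n}\to\int_{-1}^0\!\int_0^1\frac{\chi(t)\chi(t')}{2(t'-t)}\,
\E\,\Phi''\Big(\frac{\xi'-\xi}{2K^{2/3}(t'-t)^{2/3}}\Big)\,\mathrm dt'\,\mathrm dt .
\]
\end{itemize}
\end{prop}
\begin{proof}
Bounding the potential by its maximum gives $d_{V'}(n)\le C_Ks$. Let $\tilde W$ be $V'$ or $W$, and let $I$ have length between $m$ and $n$. We claim
\begin{equation}\label{lin}
\Q\Big[\Big|G(\tilde W_I)-2\sum_{t\in I}\tilde W(\gamma_t,t)\Big|\Big]=o(sn).
\end{equation}
Apply Lemma \ref{linear} with blocks of length $\ell=n/K'$. A vertex of the maximizer for a block gain lies on a path between the same endpoints whose regret is at most twice the $D$ of the block. By Lemmas \ref{F2} and \ref{transfer}, both this maximizer and $\gamma$ move by $\mathcal O(\ell^{2/3})$ in the block, and $\gamma$ has weight $2\ell+\mathcal O(\ell^{1/3})$ there. The implied constants have bounded moments. On this range $\tilde W$ varies by $\mathcal O((K')^{-2/3}s/w)$. So the block gain is $2\ell$ times the local value of $\tilde W$, up to that error. Letting $K'\to\infty$ proves \eqref{lin}.

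The sum $2\sum_{t\in I}V'(\gamma_t)$ has integral $2s|I|(1+o(1))$. With \eqref{harnack} this gives a).

For b), let $W^-$ and $W^+$ be the parts of $W$ at negative and positive times. The variable $G(W)-G(W^+)$ is $G(W^-)$ evaluated in the weights $\omega^{W^+}$. By (G),
\[
\Q[G(W)-G(W^+)]=\Q\Big[G(W^-)\prod_z(1-W^+(z))e^{W^+(z)\omega(z)}\Big].
\]
This likelihood ratio is far from $1$, but it is close to the corresponding ratio for the dual weights. Indeed, the definitions give the exact identity
\begin{equation}\label{box}
\omega(x,t)-\omega^g(x,t+2)=g(x,t)+g(x,t+2)-g(x-1,t+1)-g(x+1,t+1).
\end{equation}
Let $Y$ be the sum of \eqref{box} against $W^+(x,t)$. The product above is $e^Y$ times the likelihood ratio for dividing each $\omega^g(x,t+2)$ by $1-W^+(x,t)$. These dual weights are coordinates at time $0$, and $G(W^-)$ does not depend on them. Hence
\[
\Q[T_n(W)]=\Q[G(W^-)(e^{\hat Y}-1)],
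\]
where $\hat Y$ is $Y$ computed with the rescaled dual weights.

Sum by parts in $Y$. Affine functions drop out of \eqref{box}, so
\[
Y=\sum_{x,t}q(x,t)\big(g(x,t)-g(0,2)+2t\big),\qquad\sum|q|\le C_{K,\chi}\,sn^{-1/3}.
\]
Here $q$ equals $-\partial_x^2W^+$ up to terms whose absolute sum is $o(sn^{-1/3})$. Let $\Xi$ be $1$ plus the maximum of $n^{-1/3}|g(x,t)-g(0,2)+2t|$ over the box $[-w-1,w+1]\times(0,n+2]$. It has exponential tails by Lemma \ref{F2} a).

Rescaling the dual weights moves $g$ by at most $2\sup W$ times the oscillation of $g$ on this box. With constants depending on $K,\chi$, we get $|Y|\le Cs\Xi$ and $|\hat Y-Y|\le Cs^2\Xi$. Thus $|e^{\hat Y}-1-Y|\le Cs^2\Xi^2e^{Cs\Xi}$. Now use the first bound of Lemma \ref{tie}, \eqref{Gmom}, \eqref{lin} and H\"older's inequality:
\begin{equation}\label{response}
\Q[T_n(W)]=2\sum_{t<0}\Q[W(\gamma_t,t)\,Y]+o(s^2n).
\end{equation}

We evaluate each term in the coordinates at time $t$. Measure space in units of $2n^{2/3}$ and heights in units of $2n^{1/3}$. Under $\Pb$, the profiles $(h+g)/2$ and $(h-g)/2$ converge to independent standard Brownian motions. The density \eqref{dens} weights the first one by the product of the depths of its two ends below its maximum. Brownian motion splits at its maximum into two meanders \cite{De83}, and a meander weighted by its endpoint is a three-dimensional Bessel process \cite{Im84}. So under the probability measure proportional to $V'(\gamma_t)\Q$, the position $\gamma_t/w$ converges to $\xi$, and the profile $-g$ seen from $\gamma$ converges to an independent copy of $B+R$.

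At later times $-g$ is LPP from this profile in independent exponential weights. We apply (A). Lemmas \ref{F2} and \ref{transfer} localize the maximizer and give uniform integrability. By Brownian scaling and the stationarity of $\mathcal A_2$, the mean of $g(\gamma_{t+1})-g(x',t')$ given $\gamma_t=x$ is
\[
2(t'-t)+2(t'-t)^{1/3}\Phi\Big(\frac{x'-x}{2(t'-t)^{2/3}}\Big)+o(n^{1/3}),
\]
after averaging over $x$ with weight $V'(x)$. Here $t'-t\geq\theta n/2$. The second derivative in $x'$ of the main term is
\[
\frac1{2(t'-t)}\Phi''\Big(\frac{x'-x}{2(t'-t)^{2/3}}\Big).
\]
Insert this mean into the formula for $Y$ and sum by parts again. Finally, $\Q[V'(\gamma_t)]\sim s$, while $V'$ sums to $(1+o(1))s/2$ over the vertices at one time. So \eqref{response} is a Riemann sum for the stated integral.
\end{proof}

\subsection{Decoupling along the geodesic}
In this subsection $o(\cdot)$ refers to the limit $n\to\infty$ followed by $K\to\infty$. By Proposition \ref{smooth} a), the estimates of Section \ref{secgain} apply to both $V$ and $V'$ on all scales from $m$ to $n$. They hold with $Cd$ in place of $d$ and with constants independent of $K$.

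\begin{lem}\label{mix}
Let $b=b_{(0,m]}(V)$ or $b_{(0,m]}(V')$. Let $Y$ be a function of the weights and of $\gamma$ at times $|t|>\sqrt Km$, with $|Y|\le1$. Uniformly in $Y$,
\[
\Q[bY]=\Q[b]\;\Q\big[Y\,\big|\,|\gamma_0|\le w\big]+o(dm).
\]
\end{lem}
\begin{proof}
\emph{Step 1: localizing $b$.} If $b>0$, then some path with regret at most $2D_{(0,m]}$ joins $\gamma$ to the strip. By Lemmas \ref{moments}, \ref{F2} and \ref{transfer}, $w^{-1}\Q(b>0,|\gamma_0|>\lambda w)$ is small for large $\lambda$. By \eqref{Gmom}, we may also truncate $b$ at $\lambda dm^{1/3}$.

Call a coordinate at time $0$ \emph{inner} if it lies in $|x|\le\mu w$ and is either a step of $S_0$ or an $\omega^g$ at a time at most $m+1$. Take $\mu\gg\lambda$. As in the proof of Lemma \ref{transfer}, the inner coordinates determine the block gains along the $g$-geodesics from all edges in $|x|\le\lambda w$, outside an event of probability $Ce^{-c\mu/\lambda}$. By that lemma, this event has small $\Q$-mass.

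Thus, at the cost of an arbitrarily small multiple of $dm$, we may assume that $b/(dm^{1/3})$ is a bounded function of the inner coordinates and of the edge of $\gamma$ at time $0$, supported on $|\gamma_0|\le\lambda w$. We may also assume $\Q[b]\geq c\,dm$. The parameters $\lambda,\mu,c$ do not depend on $K$. Then the probability measures $b\,\Q/\Q[b]$ and $\Q(\cdot\mid|\gamma_0|\le w)$ both have bounded densities with respect to $\Q(\cdot\mid|\gamma_0|\le\lambda w)$. It suffices to couple them so that $Y$ agrees with probability $1-o(1)$.

\emph{Step 2: coupling the coordinates.} Sample the inner coordinates and the edge of $\gamma$ for both measures, and use the same remaining dual weights. In each configuration normalize $h$ and $g$ to vanish at the respective ends of that edge.

On either side of the inner region, $(h,g)$ is now a random walk conditioned by the Doob transform to keep $h+g$ negative. On the scale $w$ its starting point is tight and stays away from the boundary $h+g=0$. By Donsker's theorem and the explicit density, it converges to a diffusion in which $-(h+g)/2$ is a Bessel process and $(h-g)/2$ is an independent Brownian motion. This diffusion forgets its starting point in total variation.

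Put $\rho=K^{1/6}w$. We can therefore couple the two walks so that, with probability $1-o(1)$, they are at distance $o(w^{1/2})$ at $\pm\rho/2$. Remove this difference by a linear shift over the next $w$ steps. By the estimate behind \eqref{bump} and the explicit Doob density, the shift changes the law by $o(1)$ in total variation. Hence, with probability $1-o(1)$, the profiles $h(\cdot,0)$ and $g(\cdot,1)$ of the two configurations agree exactly outside $[-\rho,\rho]$.

\emph{Step 3: the difference dies out.} Let $J=[-2\rho,2\rho]$ and $\sigma=(\sqrt K-2)m$. In each configuration, the following holds with probability $1-o(1)$:
\begin{itemize}
\item $\gamma$ stays in $J$ during $[0,m+1]$, and the dual geodesics of $g$ from outside $J$ at time $m+1$ avoid $[-\rho,\rho]$ down to time $1$;
\item no dual geodesic of $h$ with $\sigma$ steps ends in $J$ at time $0$, and none of $g$ ends in $J$ at time $m+1$.
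\end{itemize}
The densities are bounded, so it suffices to check this under $\Q^\circ$. There the first statement follows from Lemmas \ref{F2} and \ref{transfer}. The second follows from Lemma \ref{land}, since $\rho/\sigma^{2/3}=\mathcal O(K^{-1/6})$.

By the first statement, the two profiles $g(\cdot,m+1)$ agree outside $J$. By the second, the dual variational problems are solved outside $J$ in both configurations. So $h$ agrees at times $t\le-\sigma$, and $g$ agrees at times $t\geq m+1+\sigma$. Hence the weights agree for $|t|>\sqrt Km$. So does $\gamma$: by Lemma \ref{planar} a), it separates the vertices whose dual geodesics end to the left of $J$ from those whose dual geodesics end to the right.
\end{proof}

\begin{prop}\label{replace}
Let $I\subset(-n,n]$ be a dyadic interval whose length is a fixed fraction of $n$. For each $p$,
\[
\|D(V_I,V'_I)+D(V'_I,V_I)\|_p=o(dn^{1/3}).
\]
\end{prop}
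\begin{proof}
Let $I'\subset I$ be an interval whose endpoints are fixed dyadic multiples of $n$. Split it into blocks $I_i$ of length $m$. Put
\[
\zeta_i=b_{I_i}(V)-b_{I_i}(V'),\qquad X=\sum_i\zeta_i,\qquad\bar G=G(V_{I'})+G(V'_{I'})\geq\sum_i|\zeta_i| .
\]
By \eqref{uT} and \eqref{crude}, $u(m)=s+\mathcal O(d^2\log K)$. With Lemma \ref{linear} and Proposition \ref{smooth} a), this gives $\Q[\zeta_i]=o(dm)$.

We bound $\Q[X^2]$. The pairs $i,j$ with $|i-j|\le\sqrt K+1$ are covered by $\mathcal O(\sqrt K)$ intervals of length $3\sqrt Km$. By \eqref{Gmom} they contribute at most
\[
C\sqrt K\,d^2(\sqrt Km)^{4/3}=CK^{-1/6}d^2n^{4/3}.
\]
Let $X_i$ be the sum of the $\zeta_j$ with $|i-j|>\sqrt K+1$. Apply Lemma \ref{mix} to $X_i\one\{|X_i|\le\lambda dn^{1/3}\}$. The truncation errors add up to at most $\Q[\bar G^2;\bar G>\lambda dn^{1/3}]$, which \eqref{Gmom} controls. Hence
\[
\Big|\sum_i\Q[\zeta_iX_i]\Big|\le\big(\lambda\,o(1)+C/\lambda\big)d^2n^{4/3}.
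\]
So $\Q[X^2]=o(d^2n^{4/3})$. With Lemma \ref{linear}, for each $\eta>0$,
\[
\Q\big(|G(V_{I'})-G(V'_{I'})|\geq\eta dn^{1/3}\big)=o(n^{2/3}).
\]
Proposition \ref{uniform}, applied to $(V,V')$ and to $(V',V)$, gives the claim for $p=1$. Interpolation with Lemma \ref{moments} gives it for all $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flow} iii)]
Fix a small dyadic $\eta$, and write $T_n$ as $T_{\eta n}$ plus the sum of $T_{2\ell}-T_\ell$ over dyadic $\ell\in[\eta n,n/2]$. By \eqref{crude}, $\Q[|T_{\eta n}(V)|]\le C\eta d^2n$. For large $K$ the same bound holds for $W$, by Lemma \ref{inter} and because $T_\ell(W)=0$ for $\ell\le\theta n/2$.

For the remaining terms use the second bound of Lemma \ref{inter}. The potentials $V$ and $V'$ are compared by Proposition \ref{replace}. The potentials $V'$ and $W$ differ on $(-n,n]$ only in three intervals of length $\mathcal O(\theta n)$, where Lemma \ref{moments} applies. Altogether,
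\[
\limsup_{K\to\infty}\limsup_{n\to\infty}\frac{|\Q[T_n(V)]-\Q[T_n(W)]|}{d^2n}\le C\eta+C_\eta\theta^{1/3}.
\]
As $K\to\infty$ and then $\theta\to0$, the integral in Proposition \ref{smooth} b) tends to
\[
\frac{\Phi''(0)}2\int_0^1\!\int_0^1\frac{\mathrm dt\,\mathrm dt'}{t+t'}=\Phi''(0)\log2 .
\]
Letting $\eta\to0$ proves \eqref{goal}. The sequence $(n,\e)$ was arbitrary, so iii) follows.
\end{proof}

\section{Positivity: proof of Theorem \ref{flow} iv)}\label{secpos}
Take $v=\one_{\{0\}}$. By i) and ii), $d(n)\le C\e$ for each fixed $n$ once $\e$ is small. So i) and iii) give, for dyadic $N\to\infty$,
\begin{equation}\label{second}
\limsup_{\e\to0}\frac{u(N)-\e}{\e^2}\le(\beta+o(1))\log N .
\end{equation}
We show that the left side is at least $c\log N$, by finding near ties on every scale.

Let $n$ be large, $r=n^{2/3}$, and let $\delta$ be small. Under $\Q^\circ$, the walk $S_0$ to the right of $\gamma$ is the Doob transform by $H$. From depth $y\geq\delta$ below $M$, it later comes within $\delta$ of $M$ with probability $1-H(y-\delta)/H(y)=\delta/(2H(y))$. Integrating over the depth after $r$ steps,
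\begin{equation}\label{twin}
\Q^\circ(S_0\geq M-\delta\text{ at distance at least $r$ to the right of }\gamma)\asymp\delta p_r\asymp\delta n^{-1/3}.
\end{equation}
On this event let $\gamma'$ be the best such edge, extended by the $h$- and $g$-geodesics. It stays weakly to the right of $\gamma$. We remove three parts of the event, choosing first $K$ and then $K'$ large.
\begin{itemize}
\item The distance between $\gamma$ and $\gamma'$ at time $0$ exceeds $Kr$. By \eqref{twin} this has probability at most $CK^{-1/2}\delta n^{-1/3}$.
\item The paths are disjoint throughout $(0,Kn]$ or throughout $(-Kn,0]$. Apply Lemma \ref{tie} on the scale $\tau=Kn/2$, with $V=0$, $w=\tau^{2/3}$ and $d=\delta\tau^{-1/3}$. The probability is at most $CK^{-1/3}\delta n^{-1/3}$.
\item The past or the future is irregular. Here regularity of the past has two parts. The $h$-geodesics from $|x|\le2Kr$ stay in $|x|\le K'r$ for $Kn$ steps and move by at most $r/4$ in the first $n/K'$ steps. Also, $h-2t$ oscillates by at most $K'n^{1/3}$ in that region. By \eqref{two} and Lemmas \ref{F2}, \ref{transfer}, this part has probability $o(1)\delta n^{-1/3}$ as $K'\to\infty$.
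\end{itemize}

A set of probability at least $c\delta n^{-1/3}$ remains. On it, $\gamma$ and $\gamma'$ differ along one loop. The loop lies within the times $[-Kn,Kn]$, lasts at least $n/K'$, and satisfies $\sum_t(\gamma'_t-\gamma_t)\geq cn^{5/3}$. From now on constants may depend on $K,K'$.

Let $\Delta_y$ be the weight that $\gamma'$ collects in column $y$ on the loop, minus the weight that $\gamma$ collects there. Then $|\sum_y\Delta_y|\le\delta$. In a time block of length $n^{1/2}$, each path moves by at most $n^{1/2}$ and has weight $2n^{1/2}+\mathcal O(n^{1/3})$. Hence
\[
\sum_yy\Delta_y=2\sum_t(\gamma'_t-\gamma_t)+\mathcal O(n^{3/2})\geq cn^{5/3}.
\]
Only $|y|\le K'r$ contributes, so $\sum_y(\Delta_y)_+\geq cn$. Choose $\delta=c'\e n^{1/3}$ with $c'$ small. Then $\sum_y(\e\Delta_y-\delta)_+\geq c\e n$.

Now return to $\Q$ and make this construction at time $t$. Let $F_{t,n}=(\e\Delta_0-\delta)_+$ if it yields a loop within $[t-Kn,t+Kn]$ that lasts at least $n/K'$, and $F_{t,n}=0$ otherwise. By translation invariance, summing over the position of $\gamma$ is the same as summing over the column $y$. The two parities of $y$ correspond to the two parities of $t$. Therefore
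\[
\Q[F_{t,n}]+\Q[F_{t+1,n}]\geq c\,\delta n^{-1/3}\e n\geq c\e^2n .
\]
If the loop lies within $(0,N]$, switching from $\gamma$ to $\gamma'$ shows that
\[
G(\e v_{(0,N]})-\e\sum_{z\in\gamma}v_{(0,N]}(z)\omega(z)\geq F_{t,n}.
\]
The left side has integral $2N(u(N)-\e)$.

Let $n$ run through the powers of a large constant up to $\sqrt N$. For each $n$, let $t$ run through times of the better parity, spaced $4Kn$ apart. Different pairs $(t,n)$ then give different loops, and $\sum_{t,n}\Q[F_{t,n}]\geq c\e^2N\log N$.

For fixed $N$, the maximum of these variables differs from their sum by $o(\e^2)$ in $L^1(\Q)$. Indeed, if two of them are positive, then $\gamma$ is within distance $N$ of the origin, and two linearly independent forms in finitely many weights are both $\mathcal O(\e)$. By \eqref{dens} and H\"older's inequality this has mass $\mathcal O(\e^{3/2})$, even when weighted by the sum of these weights. Each $F_{t,n}$ carries a further factor $\e$.

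So the left side of \eqref{second} is at least $c\log N$, and $\beta>0$. This completes the proof of Theorem \ref{flow}. \qed

\end{document}
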